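\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,thmtools,thm-restate,tcolorbox}
\usepackage[colorlinks=true,allcolors=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newtcolorbox{defbox}{colback=blue!4,colframe=blue!25,boxrule=.6pt}
\newtcolorbox{oldbox}{colback=yellow!8,colframe=yellow!60!black,boxrule=.6pt}
\newtcolorbox{resultbox}{colback=green!4,colframe=green!40!gray,boxrule=.6pt}
\newtcolorbox{questionbox}{colback=red!4,colframe=red!30,boxrule=.6pt}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
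\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{Near-Optimal Approximations for\\ Symmetric Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Symmetric submodular functions generalize the cut functions of graphs and hypergraphs. In 2013, Devanur, Dughmi, Schwartz, Sharma, and Singh asked how well such a function on $n$ elements can be approximated by a hypergraph cut function. We answer this question up to logarithmic factors, and do the same for two related algorithmic questions. For every symmetric submodular $f$ with $f(\emptyset)=0$:
\begin{itemize}
\item Some hypergraph on the same elements approximates all values of $f$ within a factor $O(n^{1/3})$. The previous bound was $n-1$.
\item In polynomial time, $f$ can be learned from random examples within a factor $\widetilde O(n^{1/3})$, under any distribution. The previous bound was $O(n^{1/2})$, due to Balcan, Harvey, and Iwata.
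\item In deterministic polynomial time, $f$ can be approximated on all sets from value queries within a factor $\widetilde O(n^{1/2})$. The best previous bound we know of is $n-1$.
\end{itemize}
All three exponents match known lower bounds.

The exponent $1/3$ comes from a dispersion argument resembling that of Hoppenworth, Mahabadi, and Tarnawski for load-balancing sparsifiers. To apply it, we prove a decomposition theorem that approximates any symmetric submodular function by a laminar sum of pieces defined by monotone functions.
\end{abstract}

\section{Introduction}

Many measures of how strongly a set is tied to its complement obey the same rules. Examples include the capacity of a cut, the connectivity of a separation in a matroid, and the mutual information between two groups of random variables.

\begin{defbox}
\begin{definition}[Connectivity function]
Let $V$ be a set of $n$ elements. A function $f\colon 2^V\to\mathbb R$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. It is \emph{symmetric} if $f(S)=f(V\setminus S)$ for all $S$. A \emph{connectivity function} is a symmetric submodular function with $f(\emptyset)=0$.
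\end{definition}
\end{defbox}

A connectivity function has exponentially many degrees of freedom. We would like to replace it with a concrete object that is small and has roughly the same values.

\begin{defbox}
\begin{definition}[Hypergraph cut approximation]
The \emph{cut function} of a hypergraph on $V$ with nonnegative weights maps $S$ to the total weight of the hyperedges meeting both $S$ and $V\setminus S$. A function $h$ is an \emph{$\alpha$-approximation} of $f$ if
\[
f(S)\le h(S)\le \alpha f(S)\qquad\text{for every }S\subseteq V.
\]
\end{definition}
\end{defbox}

For ordinary graphs, Devanur, Dughmi, Schwartz, Sharma, and Singh found the right factor using Gomory--Hu trees.

\begin{oldbox}
\begin{theorem}[\cite{DDS13}]\label{thm:prior}
Every connectivity function is $(n-1)$-approximated by the cut function of a tree, computable in polynomial time from value queries. Graph cut functions cannot always achieve a factor $o(n)$.
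\end{theorem}
\end{oldbox}

Their hard example is a single hyperedge, and they left open whether hypergraphs can do better. Beideman, Chandrasekaran, Chekuri, and Xu later showed that a polynomial loss is still unavoidable.

\begin{oldbox}
\begin{theorem}[\cite{BCCX22}]
There are connectivity functions that no hypergraph cut function approximates within a factor $o(n^{1/3}/\log^2 n)$.
\end{theorem}
\end{oldbox}

These results place the exponent between $1/3$ and $1$. Our main theorem shows that it is $1/3$.

\begin{resultbox}
\begin{restatable}{theorem}{mainthm}\label{thm:main}
Every connectivity function on $n$ elements is $O(n^{1/3})$-approximated by the cut function of a hypergraph with $O(n\log n)$ hyperedges.
\end{restatable}
\end{resultbox}

This is an improvement even if arbitrary polynomial-size representations are allowed. The best such \emph{sketch} was due to Balcan, Harvey, and Iwata~\cite{BHI12}, who obtained a factor $\sqrt n$ from the square root of a quadratic form. They used it to learn connectivity functions within $O(\sqrt n)$ in the PMAC model (Definition~\ref{def:pmac}). For both tasks the known lower bound is $\widetilde\Omega(n^{1/3})$~\cite{BH18,BHI12}. Theorem~\ref{thm:main} closes the polynomial gap for sketches, and our second result closes it for learning.

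\begin{resultbox}
\begin{restatable}{theorem}{learnthm}\label{thm:learn}
Connectivity functions are PMAC-learnable in polynomial time, under every distribution, within a factor $O(n^{1/3}\log^3 n)$.
\end{restatable}
\end{resultbox}

We also consider algorithms that query $f$ and must then be accurate on every set. For monotone submodular functions, Goemans, Harvey, Iwata, and Mirrokni~\cite{GHIM09} achieve a factor $O(\sqrt n\log n)$. For connectivity functions, we know of no earlier bound better than Theorem~\ref{thm:prior}.

\begin{resultbox}
\begin{restatable}{theorem}{querythm}\label{thm:query}
Given a value oracle for a connectivity function, an $O(\sqrt n\log n)$-approximation of it can be constructed in deterministic polynomial time.
\end{restatable}
\end{resultbox}

Here the lower bound is $\Omega(\sqrt{n/\log n})$~\cite{SF11}. Section~\ref{sec:lower} explains why each of the quoted lower bounds applies to connectivity functions.

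\paragraph{How close are symmetric functions to monotone ones?}
A \emph{polymatroid} is a monotone submodular function that vanishes on $\emptyset$. All three results rest on versions of the following decomposition.

\begin{resultbox}
\begin{theorem}\label{thm:structure}
For every connectivity function $f$ on $n\ge2$ elements, there are a laminar family $\mathcal A$ and a polymatroid $g_A$ on each $A\in\mathcal A$ such that
\[
S\longmapsto\sum_{A\in\mathcal A}\min\{g_A(S\cap A),\,g_A(A\setminus S)\}
\]
is an $(8\log_2 n)$-approximation of $f$.
\end{theorem}
\end{resultbox}

We do not know whether the logarithm is needed once laminarity is dropped.

\begin{questionbox}
\begin{question}
Is every connectivity function $O(1)$-approximated by a sum of this form over an arbitrary family of sets, with repetitions allowed?
\end{question}
\end{questionbox}

\paragraph{Related Work.}
A related argument appears in the work of Hoppenworth, Mahabadi, and Tarnawski~\cite{HMT26} on load-balancing sparsifiers, which builds on Konrad and Ros\'en~\cite{KR16}. We borrow their term ``dispersion'' for a similar overlap bound, but use none of their theorems. General limits on sketching and learning set functions were established in~\cite{BH18,BDF12}.

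Theorem~\ref{thm:structure} is in the spirit of R\"acke's hierarchical decomposition of graphs~\cite{Rac02}. Improving a balanced partition along a sparse cut is an idea used for graphs by R\"acke, Shah, and T\"aubig~\cite{RST14}. Our way of splitting a function along a partition was suggested by Razborov's argument on submodular complexity measures~\cite{Raz92}. The summands in Theorem~\ref{thm:structure} are polymatroidal cut functions in the sense of Chen, Orecchia, and Tani~\cite{COT23}.

\paragraph{AI Disclosure.}
The proofs and text were produced by an AI system. They have not been refereed or formally verified.

\section{Technical Overview}

This section is informal. It describes first the existence result and then the two algorithms.

\subsection{Hypergraph Cut Upper Bound}

There are two ingredients, a \textbf{dispersion lemma} and a \textbf{splitting lemma}.

\paragraph{Dispersion Lemma.}
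The dispersion lemma of~\cite{HMT26} says that two matchings of size $d$ in an $\alpha$-matching-contractor share at most $d/\alpha$ left vertices. Combined with a second count, this overlap bound lowers an exponent from $1/2$ to $1/3$.

The same overlap bound helps to describe a polymatroid $g$. Suppose its ground set is divided into $n/d$ groups, each of size $d$ and value at most $1$. We want to certify that $g(Y)$ is small whenever $|Y|\le d$ and $g(Y)\le1$. At most $\alpha$ groups share more than $d/\alpha$ elements with $Y$, and we pay for those groups in full. The rest of $Y$ is dispersed.

Now sample each group with probability $q=\alpha d/n$, at expected cost $\alpha$. Record the expected marginal value $w(x)$ of each element over the sample. By submodularity, one element of $Y$ from each group has total weight at most $1/q$. The dispersed part therefore has weight at most $(d/\alpha)/q=n/\alpha^2$. The certificate costs $2\alpha+n/\alpha^2$, which is $O(n^{1/3})$ for $\alpha=n^{1/3}$.

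\paragraph{Splitting Lemma.}
This argument fails for a connectivity function. A group can have value zero while its subsets have enormous values, so paying for the group says nothing about them.

We separate the connections inside the parts of a partition from the connections between them. Each part inherits its own connectivity function, and these functions sum to at most $f$. What is lost is bounded by a polymatroid $\kappa$, which measures how well a set is linked to the outside of each part. For the cheapest partition into three parts of size at most $n/2$, we show that $\kappa\le4f$ on the smaller side of every cut.

We apply dispersion to $\kappa$ and recurse on the parts. Depth $\ell$ contributes a factor $O((n/2^\ell)^{1/3})$, and these contributions add up to $O(n^{1/3})$.

\subsection{Learning Algorithm}

A learner cannot search for the cheapest partition. It instead splits along the union of a geometrically distributed number of examples. Adding one more example does not decrease the expected value of this union, and this replaces the minimality of the partition. Dispersion then gives an upper bound on $f$ that is linear in a known list of features. Linear programming finds the coefficients.

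\subsection{Value-Query Algorithm}

With value queries, finding a balanced cut and approximating a polymatroid each lose a factor of about $\sqrt n$~\cite{SF11}. We avoid paying twice by doing both with one list of linear functions. If one of them is much larger than $f$ somewhere, we obtain a cheaper partition. Otherwise, the list itself gives the estimate we need.

\section{Preliminaries}

We assume $n\ge2$. We write $f(X\mid B):=f(X\cup B)-f(B)$, $u(X):=\sum_{x\in X}u(x)$ for a vector $u$, and $H_k:=\sum_{j\le k}1/j$. A maximum over the empty set is zero.

A connectivity function is nonnegative. Submodularity for $S$ and $V\setminus T$ gives
\begin{equation}\label{eq:posi}
f(S\setminus T)+f(T\setminus S)\le f(S)+f(T).
\end{equation}
Thus each of $S\cup T$, $S\cap T$, and $S\setminus T$ has value at most $f(S)+f(T)$.

Let $\lambda(x,y)$ be the minimum value of a set containing $x$ but not $y$, attained by $T_{xy}$. Put $\lambda(S):=\max_{x\in S,\,y\notin S}\lambda(x,y)$. Writing $S=\bigcup_{x\in S}\bigcap_{y\notin S}T_{xy}$, as in~\cite{DDS13}, shows that
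\begin{equation}\label{eq:scale}
\lambda(S)\le f(S)\le n^2\lambda(S).
\end{equation}

\begin{fact}[Edmonds~\cite{Edm70}]\label{fact:base}
For a polymatroid $g$ and a set $Y$, the greedy algorithm finds a vector $u\ge0$ supported on $Y$ with $u(Y)=g(Y)$ and $u(X)\le g(X)$ for all $X$.
\end{fact}

We call $u$ a \emph{base of $Y$}. It shows that $g$ is fractionally subadditive: if weights $a_X\ge0$ cover every element of $Y$ at least once, then $g(Y)\le\sum_Xa_Xu(X)\le\sum_Xa_Xg(X)$.

A \emph{coverage function} has the form $c(Y)=\sum_Xa_X\one[Y\cap X\ne\emptyset]$ with all $a_X\ge0$. These functions form a closed cone. The next fact extends an observation of~\cite{DDS13} on budgeted additive functions.

\begin{fact}\label{fact:trunc}
For every coverage function $c$ and $t>0$, some coverage function lies between $\frac12\min\{t,c\}$ and $\min\{t,c\}$.
\end{fact}
\begin{proof}
Keep each $X$ independently with probability $1-e^{-a_X/t}$, and let $X^*$ be the union of the kept sets. Take the function $Y\mapsto t\Pr[Y\cap X^*\ne\emptyset]=t(1-e^{-c(Y)/t})$.
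\end{proof}

In both of our computational models, running times may depend polynomially on the bit length of the values of $f$.

\begin{defbox}
\begin{definition}[PMAC learning~\cite{BH18}]\label{def:pmac}
The learner receives pairs $(S,f(S))$, with the sets drawn independently from an unknown distribution $\mathcal D$. It learns within a factor $\alpha$ if, in time $\mathrm{poly}(n,1/\varepsilon,1/\delta)$ and with probability at least $1-\delta$, it outputs an efficiently computable $\tilde f$ satisfying
\[
\Pr_{S\sim\mathcal D}\bigl[\tilde f(S)\le f(S)\le\alpha\tilde f(S)\bigr]\ge1-\varepsilon.
\]
\end{definition}
\end{defbox}

\begin{defbox}
\begin{definition}[Value-query model]
The algorithm may ask for $f(S)$ on sets of its choice. Its output must be computable on every set in polynomial time without further queries.
\end{definition}
\end{defbox}

\section{Hypergraph Cut Upper Bound}

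This section proves Theorem~\ref{thm:structure} and then our main result.

\begin{resultbox}\mainthm*\end{resultbox}

\subsection{Splitting Lemma}

The following notation is used in all three proofs.

\begin{defbox}
Let $f$ be a connectivity function on $A$. Let $A_1,\dots,A_k$ be an ordered partition of $A$, with empty parts allowed, and put $B_i:=A_1\cup\dots\cup A_i$.
\begin{itemize}
\item For $X\subseteq A_i$, let $f_i(X):=\frac12\bigl(f(X\mid B_{i-1})+f(X\mid A\setminus B_i)\bigr)$.
\item Let $\rho(Z):=\sum_if(Z\cap A_i)$. The \emph{cost} of the partition is $\rho(A)$.
\item Let $\kappa(Y):=\min_{Y\subseteq Z\subseteq A}\rho(Z)$ and $\kappa^*(S):=\min\{\kappa(S\cap A),\kappa(A\setminus S)\}$.
\end{itemize}
\end{defbox}

\begin{lemma}[Splitting lemma]\label{lem:split}
Each $f_i$ is a connectivity function on $A_i$, and $\kappa$ is a polymatroid. For every $S\subseteq A$,
\[
\sum_if_i(S\cap A_i)\le f(S)\le\sum_if_i(S\cap A_i)+2\kappa^*(S).
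\]
\end{lemma}
\begin{proof}
The function $f_i$ is submodular and vanishes on $\emptyset$. It is symmetric because
\[
2f_i(X)=f(B_{i-1}\cup X)+f\bigl(B_{i-1}\cup(A_i\setminus X)\bigr)-f(B_{i-1})-f(B_i).
\]
The function $\rho$ is nonnegative and submodular, with $\rho(\emptyset)=0$. So $\kappa(\emptyset)=0$, and $\kappa$ is monotone by definition. Taking the union and intersection of two minimizers shows that $\kappa$ is submodular.

Write $S_i:=S\cap A_i$. Submodularity gives
\[
\sum_if(S_i\mid B_{i-1})\le\sum_if(S_i\mid S\cap B_{i-1})=f(S).
\]
The same holds with the order of the parts reversed. Averaging proves the first inequality.

For the second, define for $X\subseteq A_i$
\[
\psi_i(X):=f(X)-f(X\mid A\setminus A_i)=f(X)+f(A_i)-f(A_i\setminus X).
\]
The first expression and submodularity show that $\psi_i$ is monotone. The second shows that $\psi_i(X)\le2f(X)$. We also have $f_i(X)\ge f(X\mid A\setminus A_i)$ and $f(S)\le\sum_if(S_i)$. Hence, for every $Z\supseteq S$,
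\[
f(S)-\sum_if_i(S_i)\le\sum_i\psi_i(S_i)\le\sum_i\psi_i(Z\cap A_i)\le2\rho(Z).
\]
So the left side is at most $2\kappa(S)$. It is unchanged by complementing $S$, so it is at most $2\kappa^*(S)$.
\end{proof}

We now iterate. A \emph{hierarchy} starts from the cluster $V$ at depth $0$. Every cluster $A$ with $|A|\ge2$ is called \emph{internal} and receives an ordered partition into proper subsets. The nonempty parts are its children.

Starting with $f_V:=f$, Lemma~\ref{lem:split} defines a connectivity function $f_A$ on each cluster and a polymatroid $\kappa_A$ on each internal cluster. A connectivity function on one element is zero. Induction therefore gives, for every hierarchy and every $S\subseteq V$,
\begin{align}
\sum_{A\text{ at depth }\ell}f_A(S\cap A)&\le f(S)\qquad\text{for every }\ell,\label{eq:level}\\
f(S)&\le2\sum_{A\text{ internal}}\kappa_A^*(S).\label{eq:total}
\end{align}

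\subsection{Choosing the Partitions}

A \emph{tripartition} of $A$ has three parts, possibly empty, each of size at most $|A|/2$. One exists whenever $|A|\ge2$.

\begin{lemma}[Exchange lemma]\label{lem:exchange}
Given a tripartition of $A$ and a set $Z\subseteq A$ with $|Z|\le|A|/2$, we can form a tripartition of cost at most $\rho(A)-\rho(Z)+4f(Z)$.
\end{lemma}
\begin{proof}
For $i\ne j$, applying~\eqref{eq:posi} to $Z\setminus A_i$ and $Z\setminus A_j$ gives
\[
f(Z\cap A_i)+f(Z\cap A_j)\le f(Z\setminus A_i)+f(Z\setminus A_j).
\]
Summing over the three pairs yields $\rho(Z)\le\sum_if(Z\setminus A_i)$. Next, applying~\eqref{eq:posi} to $A_i$ and $Z$ gives
\[
\sum_if(A_i\setminus Z)\le\rho(A)+3f(Z)-\sum_if(Z\setminus A_i)\le\rho(A)+3f(Z)-\rho(Z).
\]
Thus the four parts $Z$, $A_1\setminus Z$, $A_2\setminus Z$, $A_3\setminus Z$ satisfy the cost bound, and each has size at most $|A|/2$. Merge the two smallest. Their union has size at most $|A|/2$, and the cost does not increase.
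\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Give each internal cluster $A$ a tripartition of minimum cost under $f_A$. By Lemma~\ref{lem:exchange}, $\kappa_A(Z)\le\rho(Z)\le4f_A(Z)$ whenever $|Z|\le|A|/2$. One side of every cut is that small, so
\begin{equation}\label{eq:linked}
\kappa_A^*(S)\le4f_A(S\cap A).
\end{equation}
Internal clusters occur at no more than $\log_2n$ depths. Take $g_A:=2\kappa_A$ and apply \eqref{eq:level}, \eqref{eq:total}, and~\eqref{eq:linked}.
\end{proof}

\subsection{Warm-up}

A coverage function can be turned into a hypergraph by adding a random root to each of its sets.

\begin{proposition}\label{prop:transfer}
Suppose that, for every $N$, each polymatroid on at most $N$ elements is $\gamma(N)$-approximated by a coverage function. Then each connectivity function on $n$ elements is approximated by a hypergraph cut function within a factor
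\[
16\sum_{0\le\ell<\log_2n}\gamma(n/2^\ell).
\]
\end{proposition}
\begin{proof}
Use the hierarchy of minimum-cost tripartitions. Fix an internal cluster $A$ at depth $\ell$, and put $\gamma:=\gamma(n/2^\ell)$. If $\kappa_A(A)=0$, set $h_A:=0$. Otherwise, let $c(Y)=\sum_Xa_X\one[Y\cap X\neq\emptyset]$ be a $\gamma$-approximation of $\kappa_A$, and let $m$ be a base of $A$ in $\kappa_A$.

For each $X$ and each $r\in A$, create the hyperedge $X\cup\{r\}$ with weight $a_Xm(r)/m(A)$. It is cut exactly when $X$ meets the side avoiding $r$. So the resulting cut function satisfies
\[
h_A(S)=\frac{m(A\setminus Y)}{m(A)}\,c(Y)+\frac{m(Y)}{m(A)}\,c(A\setminus Y),
\]
where $Y$ is either of $S\cap A$ and $A\setminus S$. This is at least $\kappa_A^*(S)$. Choosing the side $Y$ that attains $\kappa_A^*(S)$ and using $c(A)\le\gamma m(A)$, we also get
\[
h_A(S)\le\gamma\kappa_A(Y)+\gamma m(Y)\le2\gamma\kappa_A^*(S).
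\]
The function $2\sum_Ah_A$ has the required bounds by \eqref{eq:level}, \eqref{eq:total}, and~\eqref{eq:linked}.
\end{proof}

The published bound $\gamma(N)=O(\sqrt N\log N)$~\cite{GHIM09,DDS13} now gives hypergraph approximations with factor $O(\sqrt n\log n)$. Dispersion supplies the remaining improvement.

\subsection{A Dispersion Argument}

The sampling step below is a version of Karger's principle that a random sample nearly spans a matroid~\cite{Kar98}.

\begin{lemma}[Dispersion lemma]\label{lem:disp}
Let $g$ be a polymatroid, let $T_1,\dots,T_k$ be sets, and let $q_1,\dots,q_k\ge0$. There is a polymatroid $F\le g$, with singleton values $w(x):=F(\{x\})$, such that every $Y$ satisfies
\[
g(Y)\le\sum_jq_jg(T_j)+F(Y)
\qquad\text{and}\qquad
\sum_jq_j\max_{x\in Y\cap T_j}w(x)\le g(Y).
\]
In particular, for $a>0$, the indices with $|Y\cap T_j|\le aq_j$ contribute at most $a\,g(Y)$ to $\sum_jw(Y\cap T_j)$.
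\end{lemma}
\begin{proof}
Select each $j$ independently with probability $\min\{1,q_j\}$. Let $U$ be the union of the selected sets, and let $U_{<j}$ be the union of those with index below $j$. Put $F(Y):=\E\,g(Y\mid U)$. The first inequality follows from $g(Y)\le g(U)+g(Y\mid U)$. For the second,
\[
g(Y)\ge g(Y\cap U)=\sum_{j\text{ selected}}g(Y\cap T_j\mid Y\cap U_{<j})
\ge\sum_{j\text{ selected}}g(Y\cap T_j\mid U_{<j}).
\]
The selection of $j$ is independent of $U_{<j}$, and $U_{<j}\subseteq U$. Taking expectations gives $g(Y)\ge\sum_j\min\{1,q_j\}F(Y\cap T_j)$. If $q_j>1$, then $F(Y\cap T_j)=0$, so we may replace the minimum by $q_j$. Finally, $w(x)\le F(Y\cap T_j)$ for $x\in Y\cap T_j$.
\end{proof}

To apply this to the polymatroids $\kappa_A$, we need groups. We take a fractional family, chosen as in the ellipsoidal approximation of~\cite{GHIM09}.

\begin{lemma}\label{lem:pieces}
The hypothesis of Proposition~\ref{prop:transfer} holds with $\gamma(N)=O(N^{1/3})$.
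\end{lemma}
\begin{proof}
Let $g$ be a polymatroid on $N$ elements. Elements of value zero do not affect $g$, so assume there are none.

\emph{The groups.} Choose weights $\mu_T\ge0$ on nonempty sets, subject to $\sum_T\mu_Tg(T)^2=1$, to maximize $\prod_xr_x$, where $r_x:=\sum_{T\ni x}\mu_T$. All $r_x$ are positive. For $Y\ne\emptyset$, move $\mu$ toward the solution that puts weight $g(Y)^{-2}$ on $Y$ alone. The derivative of $\sum_x\ln r_x$ cannot be positive, so
\begin{equation}\label{eq:charge}
\sum_{x\in Y}1/r_x\le Ng(Y)^2.
\end{equation}

\emph{One scale.} Fix $t>0$ and apply Lemma~\ref{lem:disp} with $q_T:=t\mu_Tg(T)$. Let $T^s:=\{x\in T:1/r_x>s\}$, and define
\[
h_t(Y):=\sum_T\mu_T\int_0^\infty\min\{g(T),\,w(Y\cap T^s)\}\,ds.
\]
The sets $Y\cap T^s$, weighted by $\mu_T\,ds$, cover each element of $Y$ exactly once. Each minimum is at least $F(Y\cap T^s)$. Hence $F(Y)\le h_t(Y)$ by fractional subadditivity. Since $\sum_Tq_Tg(T)=t$,
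\begin{equation}\label{eq:htlower}
g(Y)\le t+h_t(Y).
\end{equation}

For an upper bound, fix $Y\neq\emptyset$ and $a>0$. Let $s_T$ be the least $s\ge0$ with $\int_s^\infty|Y\cap T^v|\,dv\le a\,g(T)$. The ranges $s\ge s_T$ are the dispersed part. By Lemma~\ref{lem:disp}, they contribute at most
\[
\sum_T\mu_T\,a\,g(T)\max_{x\in Y\cap T}w(x)\le a\,g(Y)/t.
\]
The range $s<s_T$ contributes at most $\mu_Ts_Tg(T)$. If $s_T>0$, then
\[
s_Tg(T)=\frac{s_T}{a}\int_{s_T}^\infty|Y\cap T^v|\,dv
\le\frac1a\int_0^\infty v\,|Y\cap T^v|\,dv=\frac1{2a}\sum_{x\in Y\cap T}r_x^{-2}.
\]
By~\eqref{eq:charge}, these ranges contribute at most $Ng(Y)^2/(2a)$ in total. Optimizing $a$ gives
\begin{equation}\label{eq:htupper}
h_t(Y)\le\sqrt{2Ng(Y)^3/t}.
\end{equation}

\emph{All scales.} Let $h(Y):=\sum_t\min\{t,h_t(Y)\}$, summed over all integer powers of two. By~\eqref{eq:htlower}, every term with $t\le g(Y)/2$ equals $t$, so $h(Y)\ge g(Y)/2$. Put $t_0:=(2N)^{1/3}g(Y)$. By~\eqref{eq:htupper},
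\[
h(Y)\le\sum_{t\le t_0}t+\sum_{t>t_0}t_0\sqrt{t_0/t}\le6t_0.
\]
Each $h_t$ is a finite nonnegative combination of truncated additive functions. Applying Fact~\ref{fact:trunc} to these, and then to the truncation at $t$, gives a coverage function between $h/4$ and $h$. Eight times this function is an $O(N^{1/3})$-approximation of $g$.
\end{proof}

\subsection{Completing the Upper Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:transfer} and Lemma~\ref{lem:pieces} give a hypergraph with factor $\sum_\ell O((n/2^\ell)^{1/3})=O(n^{1/3})$. Chen, Khanna, and Nagda~\cite{CKN20} prove that every weighted hypergraph on $n$ vertices has a reweighted subhypergraph with $O(\varepsilon^{-2}n\log n)$ hyperedges that preserves all cuts within $1\pm\varepsilon$. Apply this with $\varepsilon=1/2$ and double the weights.
\end{proof}

\section{Learning Algorithm for Connectivity Functions}

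We turn to the setting in which only random examples are available.

\begin{resultbox}\learnthm*\end{resultbox}

\subsection{Splitting without knowing the function}

\begin{lemma}[Oblivious splitting]\label{lem:oblivious}
Let $|A|\ge2$, and let $Z$ be uniform on a list of $M$ subsets of $A$. Suppose that each has size at most $|A|/2$ and that their union misses at most one element. From the list alone, in expected polynomial time, we can sample a set $B$ with $|A|/8\le|B|\le3|A|/4$ such that every connectivity function $f$ on $A$ satisfies
\[
\E\bigl[f(Z\cap B)+f(Z\setminus B)\bigr]\le27\,\E f(Z).
\]
Here $B$ and $Z$ are independent.
\end{lemma}
\begin{proof}
Let $\tau$ be geometric on $\{0,1,\dots\}$ with mean $\theta$, and let $B$ be the union of $\tau$ independent copies of $Z$. The set $B\cup Z$ is distributed as $B$ conditioned on $\tau\ge1$. Since $f\ge0$ and $f(\emptyset)=0$, we have $\E f(B)\le\E f(B\cup Z)$. Submodularity then gives $\E f(Z\cap B)\le\E f(Z)$. Also $f(Z\setminus B)\le f(Z)+f(Z\cap B)$. So the desired bound holds with $3$ in place of $27$, before imposing the size condition.

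It suffices to choose $\theta$ so that the size condition has probability at least $1/9$, and to resample until it holds. With $p_x:=\Pr[x\in Z]$, we have
\[
\E|B|=\sum_{x\in A}\frac{\theta p_x}{1+\theta p_x}.
\]
This is at most $|A|/4$ for $\theta=1/2$ and at least $|A|/4$ for $\theta\ge M$. It at most doubles when $\theta$ doubles. We can therefore find $\theta\le2M$ with $|A|/4\le\E|B|\le|A|/2$.

Let $\xi:=\Pr[|B|\ge|A|/8]$ and $\zeta:=\Pr[|B|>3|A|/4]$. The bounds on the mean give $\xi\ge1/7$ and $\zeta\le2/3$. When the growing union first reaches size $|A|/8$, it has size below $5|A|/8$. Conditioned on this happening, the union of the later sets is a fresh copy of $B$. Hence $\zeta\le\xi^2$, and $\xi-\zeta\ge\xi-\min\{\xi^2,2/3\}\ge1/9$.
\end{proof}

\subsection{Constructing a test}

Let $\cS$ be the list of training sets. Fix $b\ge0$ and a nonempty sublist $\cL$ of $M$ sets, all of value at most $b$. We construct a test that accepts many sets of $\cL$ and no training set of much larger value. The parameters are
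\begin{gather*}
D:=\lceil\log_{8/7}n\rceil,\qquad N:=nD,\qquad R:=\lceil4N(1+\ln(4N))\rceil,\\
t:=\lceil R^{1/3}\rceil,\qquad K:=\lceil4N\ln(10N)\rceil,\qquad
\beta:=\lceil1296\,tDH_K\rceil=O(n^{1/3}\log^3n).
\end{gather*}

First merge elements that no set of $\cL$ separates. The test rejects every set that splits a merged class. If $b=0$ or there is only one class, every union of classes has value zero, and the test accepts all such unions. Otherwise, regard $f$ as a connectivity function on the classes and run the following procedure.

\begin{tcolorbox}[colback=white,colframe=black,boxrule=.5pt]
\textsc{Find-Test}
\begin{enumerate}
\item \emph{Build a hierarchy.} Let $S_A$ be $S\cap A$ if this has size at most $|A|/2$, and $A\setminus S$ otherwise. Split each internal cluster $A$ into $B$ and $A\setminus B$ by applying Lemma~\ref{lem:oblivious} to $(S_A)_{S\in\cL}$. Encode any set $S$ as
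\[
Y(S):=\{(x,A):A\text{ internal},\ x\in S_A\}.
\]
We call the pairs $(x,A)$ \emph{points}. There are at most $N$ of them.
\item \emph{Prune the list.} Let $\deg(y)$ count the surviving $S\in\cL$ with $y\in Y(S)$. If some point has $0<\deg(y)<M/(4N)$, delete all sets counted by it. Otherwise, delete any one set with $\sum_{y\in Y(S)}1/\deg(y)>R/M$. Repeat until neither rule applies.
\item \emph{Form groups.} Let $T_1,\dots,T_K$ be the encodings of independent uniform survivors, and put $L_j:=T_j\setminus\bigcup_{i<j}T_i$. Call $S$ \emph{eligible} if $Y(S)\subseteq\bigcup_jL_j$. Call $j$ \emph{heavy} for $S$ if $|Y(S)\cap L_j|>t^2/j$, and \emph{light} otherwise.
\item \emph{Solve a linear program.} For nonnegative variables $c_0,\dots,c_K$ and $w(y)$, put
\[
\Phi(S):=c_0+\sum_{j\text{ heavy}}c_j+\sum_{j\text{ light}}w(Y(S)\cap L_j).
\]
Minimize the average of $\Phi$ over the survivors, subject to $\Phi(S)\ge f(S)$ for every eligible $S\in\cS$.
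\end{enumerate}
The run \emph{succeeds} if every survivor is eligible and the optimum is at most $\beta b$.
\end{tcolorbox}

\subsection{Analysis}

Let $p_y$ be the fraction of survivors whose encoding contains $y$.

\begin{claim}\label{clm:prune}
At least $M/2$ sets survive. Every positive $p_y$ is at least $1/(4N)$, and every survivor satisfies $\sum_{y\in Y(S)}1/p_y\le R$.
\end{claim}
\begin{proof}
The first rule is applied at most once per point, so it deletes at most $M/4$ sets. When the second rule deletes $S$, charge $1/\deg(y)$ to each $y\in Y(S)$. A point is charged at distinct integer degrees in $[M/(4N),M]$, so its total charge is at most $1+\ln(4N)$. Each deletion charges more than $R/M$, so there are at most $M/4$ of them. The other assertions follow from the stopping condition and $p_y\ge\deg(y)/M$.
\end{proof}

\begin{lemma}\label{lem:success}
A run of \textsc{Find-Test} succeeds with probability at least $2/5$.
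\end{lemma}
\begin{proof}
Define a polymatroid on the points by
\[
g(Y):=2\sum_{A\text{ internal}}\kappa_A(\{x:(x,A)\in Y\}).
\]
It is used only in the analysis. By~\eqref{eq:total}, $f(S)\le g(Y(S))$ for every $S$.

Any two elements are separated by a set of $\cL$, so the sets $S_A$ miss at most one element of $A$. Also, $f_A$ is determined before $A$ is split. Lemma~\ref{lem:oblivious} thus applies to $f_A$. Together with $\kappa\le\rho$ and~\eqref{eq:level}, it shows that the average of $g(Y(S))$ over $\cL$ has expectation at most $54Db$. Let $G$ be the average over the survivors. By Claim~\ref{clm:prune}, $\E G\le108Db$.

Now fix the outcome of steps 1 and 2. Apply Lemma~\ref{lem:disp} to the groups $L_j$ with $q_j:=t/j$. Take its weights $w$, together with $c_0:=\sum_jq_jg(L_j)$ and $c_j:=g(L_j)$. This solution is feasible, because every eligible $S$ satisfies
\[
f(S)\le g(Y(S))\le c_0+\sum_jF(Y(S)\cap L_j)\le\Phi(S).
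\]

We bound its expected objective. Let $Y$ encode a fresh uniform survivor. We have $\E c_0\le tH_KG$. A light index has $|Y\cap L_j|\le tq_j$, so the light indices contribute at most $tG$ by Lemma~\ref{lem:disp}. For a heavy index, use $p^2(1-p)^{j-1}\le4/j^2$ and Claim~\ref{clm:prune} to get
\begin{align*}
\E\bigl[c_j\one[j\text{ heavy}]\bigr]
&\le\frac{j}{t^2}\,\E\bigl[g(T_j)\,|Y\cap L_j|\bigr]\\
&=\frac{j}{t^2}\,\E\Bigl[g(T_j)\sum_{y\in T_j}p_y(1-p_y)^{j-1}\Bigr]
\le\frac{4RG}{t^2j}\le\frac{4tG}{j}.
\end{align*}
The expected objective is therefore at most $6tH_KG$. Averaging over step 1 bounds it by $\beta b/2$, so the optimum exceeds $\beta b$ with probability at most $1/2$. Finally, some survivor is ineligible with probability at most $N(1-1/(4N))^K\le1/10$.
\end{proof}

\paragraph{The test.}
Repeat the procedure until it succeeds. Round each variable up to a multiple of $\beta b/(1+K+N)$, and cap it at $4\beta b$. Accept $S$ if it is eligible and the resulting value of $\Phi(S)$ is at most $3\beta b$.

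Rounding adds at most $\beta b$ to $\Phi$, so by Markov's inequality the test accepts at least half of the survivors. That is at least a quarter of $\cL$. An accepted set uses no capped variable, so every accepted training set has $f(S)\le3\beta b$. The classes, hierarchy, groups, and rounded variables take $\widetilde O(n)$ bits to describe.

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Draw $Q$ examples. The \emph{scale} of an example is its value rounded up to a power of two, or zero if its value is zero. For each scale $b$ that occurs, repeatedly construct a test for the examples of scale $b$ that no test of this scale has yet accepted. This takes $O(\log Q)$ tests per scale.

Let $\tilde f(S)$ be half the smallest scale of a test accepting $S$, and zero if there is none. Every training set satisfies $\tilde f(S)\le f(S)\le6\beta\tilde f(S)$.

We finish with Occam's razor~\cite{BEHW87}. By~\eqref{eq:scale}, all scales lie in a set of $O(n^2\log n)$ numbers determined by $f$. Thus $\tilde f$ lies in a class of $\exp(\widetilde O(n^3)\log Q)$ functions that does not depend on the sample. A function that violates the guarantee with probability above $\varepsilon$ satisfies it on all examples with probability at most $e^{-\varepsilon Q}$. A polynomial $Q$ makes the union bound at most $\delta/2$. The expected running time is polynomial, and stopping after $2/\delta$ times its bound adds at most $\delta/2$ to the failure probability.
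\end{proof}

\section{Value-Query Algorithm for Connectivity Functions}

Our last upper bound turns the exchange lemma into a local search.

\begin{resultbox}\querythm*\end{resultbox}

We combine greedy bundles, as in Cohavi and Dobzinski~\cite{CD17}, with signed demands, as in Svitkina and Fleischer~\cite{SF11}. We use throughout that a submodular function can be minimized in deterministic polynomial time~\cite{GLS81}.

\subsection{The local search}

Compute all values $\lambda(x,y)$. Sets with $\lambda(S)=0$ have value zero by~\eqref{eq:scale}. For each positive value $b$ that occurs, we build a separate estimate for the sets with $\lambda(S)=b$. Merge all pairs with $\lambda(x,y)>b$, and divide $f$ by $b$. By~\eqref{eq:scale}, we now have $f\le n^2$ everywhere, and we need only estimate sets with $f(S)\ge1$.

Let $\eta$ be the largest power of two not exceeding $1/(8n^3)$. We build a hierarchy from the top down. At an internal cluster $A$, start with any tripartition and repeat the following steps. Here $\rho$ and $\kappa$ refer to $f_A$ and the current tripartition.

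\begin{enumerate}
\item Call $I$ \emph{$\theta$-independent} if $\theta|X\cap I|\le\kappa(X)$ for all $X\subseteq A$. For each power of two $\theta\in[\eta,3n^2]$, start from $A$ and repeatedly remove a maximal $\theta$-independent subset of the remaining elements, until that subset is empty. Call the removed sets \emph{$\theta$-bundles}.
\item Let $m$ be a base of $A$ in $\kappa$. Assign the elements of $A$ to distinct columns of a Sylvester--Hadamard matrix of order at most $2|A|$. For every $\theta$-bundle $I$ and every row $\sigma$, define the linear function
\[
d(X):=\theta\sum_{x\in I}\sigma_x\Bigl(\one[x\in X]-\frac{m(X)}{m(A)}\Bigr).
\]
\item If $d(X)>8f_A(X)+2\eta$ for some $d$ and $X$, apply Lemma~\ref{lem:exchange} to the smaller of $X$ and $A\setminus X$, and start again. Otherwise, stop and store $\Delta_A(X):=\max_d|d(X)|$.
\end{enumerate}

\subsection{Analysis}

\begin{lemma}\label{lem:stop}
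The search takes polynomial time, and $\Delta_A(X)\le8f_A(X)+2\eta$ for all $X\subseteq A$.
\end{lemma}
\begin{proof}
We have $d(A\setminus X)=-d(X)$, so the stopping rule gives the bound on $\Delta_A$. Every $\theta$-bundle satisfies $0<\theta|I|\le\kappa(A)=m(A)$. Hence
\[
|d(X)|\le\theta|X\cap I|+m(X)\le2\kappa(X)\le2\rho(X).
\]
The set $Z$ used for an exchange thus has $\rho(Z)>4f_A(Z)+\eta$, and the cost falls by more than $\eta$. By~\eqref{eq:level}, the initial cost is at most $3n^2$. So there are $O(n^5)$ exchanges.

Evaluating $\kappa$, testing independence, and the search in step 3 are submodular minimizations. A value of $f_A$ needs four values of its parent function. The depth is at most $\log_2n$, so it needs at most $n^2$ queries to $f$.
\end{proof}

\begin{lemma}\label{lem:witness}
For every $X\subseteq A$, we have $\kappa_A^*(X)\le24H_n\sqrt{|A|}\,\Delta_A(X)+2\eta nH_n$.
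\end{lemma}
\begin{proof}
Write $\kappa:=\kappa_A$. Choose $Y\in\{X,A\setminus X\}$ with $m(Y)\le m(A)/2$. We bound $\kappa(Y)$, which we may assume is positive. Let $u_1\ge u_2\ge\cdots$ be the entries of a base of $Y$. Some $k$ satisfies $ku_k\ge\kappa(Y)/H_n$. If $u_k<2\eta$, we are done. Otherwise, the search uses a power of two $\theta\in(u_k/4,u_k/2]$. Let $W\subseteq Y$ carry the $k$ largest entries, so that $\kappa(Z)\ge2\theta|Z\cap W|$ for all $Z$.

Suppose that a maximal $\theta$-independent set $I$ is chosen when $W'$ is the remaining part of $W$. The slack $s(Z):=\kappa(Z)-\theta|Z\cap I|$ is nonnegative and submodular, hence subadditive. By maximality, each $x\in W'\setminus I$ lies in a set of slack less than $\theta$. The union $Z$ of these sets satisfies
\[
2\theta|W'\setminus I|\le\kappa(Z)\le\theta|W'\setminus I|+\theta|I|.
\]
It follows that $|I|\ge|W'|/2$.

The bundles removed while $|W'|\ge k/2$ therefore have size at least $k/4$. There are at most $4|A|/k$ of them, and they cover at least half of $W$. So one bundle $I$ has $|I\cap W|\ge k^2/(8|A|)$. The columns of the Hadamard matrix are orthogonal, so for this bundle the average of $d(Y)^2$ over the rows is
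\[
\theta^2\sum_{x\in I}\Bigl(\one[x\in Y]-\frac{m(Y)}{m(A)}\Bigr)^2\ge\frac{\theta^2|I\cap W|}{4}\ge\frac{\theta^2k^2}{32|A|}.
\]
Thus $\Delta_A(X)=\Delta_A(Y)\ge\theta k/(6\sqrt{|A|})\ge\kappa(Y)/(24H_n\sqrt{|A|})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Put $h(S):=48H_n\sum_{A\text{ internal}}\sqrt{|A|}\,\Delta_A(S\cap A)$, and let $f(S)\ge1$. There are fewer than $n$ internal clusters. By~\eqref{eq:total} and Lemma~\ref{lem:witness},
\[
f(S)\le h(S)+4\eta n^2H_n\le h(S)+\tfrac12,
\]
so $f(S)\le2h(S)$. By~\eqref{eq:level} and Lemma~\ref{lem:stop},
\[
h(S)\le48H_n\sum_{\ell\ge0}\sqrt{n/2^\ell}\,\bigl(8f(S)+2\eta n\bigr)=O(\sqrt n\log n)\,f(S).
\]
We output $2h(S)$, with the scaling undone. It is computed from the stored values $\lambda(x,y)$ and the stored linear functions alone.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lower}

The lower bounds are not new. For polymatroids, the following factors are necessary:
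\begin{itemize}
\item $\Omega(n^{1/3}/\log^2n)$ for approximation by coverage functions~\cite{DDS13};
\item $\widetilde\Omega(n^{1/3})$ for polynomial-size sketches and for PMAC learning~\cite{BH18};
\item $\Omega(\sqrt{n/\log n})$ for approximation from polynomially many value queries~\cite{SF11}.
\end{itemize}
For completeness, we recall why they hold for connectivity functions too.

Given a polymatroid $g$ on $V$, add an element $r$. Let $f(S)$ be the value under $g$ of the side of the cut that avoids $r$. Then $f$ is symmetric. Submodularity is inherited from $g$ when two sets both contain $r$ or both avoid it. In the remaining case it reads $g(X)+g(Y)\ge g(X\setminus Y)+g(Y\setminus X)$, which holds by monotonicity. Since $f=g$ on subsets of $V$, and each query to $f$ is one query to $g$, the last two bounds transfer.

For the first, let a hypergraph cut function $h$ be an $\alpha$-approximation of $f$. Discard hyperedges of size one, and let $c(Y)$ be the weight of the hyperedges meeting $Y\subseteq V$. A uniformly random subset $Y'\subseteq Y$ cuts each of these with probability at least $1/2$. Therefore
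\[
g(Y)\le h(Y)\le c(Y)\le2\,\E h(Y')\le2\alpha\,g(Y),
\]
and the coverage function $c$ is a $2\alpha$-approximation of $g$. The factors in Theorems~\ref{thm:main}, \ref{thm:learn}, and~\ref{thm:query} are thus optimal up to polylogarithmic terms.

\end{document}
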